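# Local Langlands in families in depth zero for unramified groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let G be an unramified reductive group over a non-archimedean local field of residue characteristic p. We prove that, over $\overline{\mathbb Z}[1/p]$, the endomorphism ring of the depth-zero Gelfand–Graev representation is the ring of functions on the stack of tame Langlands parameters. There is no restriction on p, and no other prime is inverted. We also prove the analogous statement for finite reductive groups, including at bad primes.

## 1. Introduction

Let F be a non-archimedean local field with integers $\mathcal O$, uniformizer ϖ and residue field $k=\mathbb F_q$ of characteristic p. Put $\Lambda=\overline{\mathbb Z}[1/p]\subset\mathbb C$. Let G be an unramified connected reductive F-group, $\hat G$ its dual group over Λ, and ϑ the pinned automorphism of $\hat G$ given by Frobenius. The scheme of tame parameters and its ring of invariants are
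$$Z_G=\{(\mathrm{Fr},\sigma)\in\hat G\vartheta\times\hat G:\ \mathrm{Fr}\,\sigma\,\mathrm{Fr}^{-1}=\sigma^q\},\qquad A_G=\mathcal O(Z_G)^{\hat G}.$$

Fix a Whittaker datum (U,ψ), and let $\mathcal W_0$ be the depth-zero summand of $\text{c-Ind}_{U(F)}^{G(F)}\psi$ over Λ. An irreducible representation is *generic of depth zero* if it receives a nonzero map from $\mathcal W_0$.

The local Langlands in families conjecture of Dat, Helm, Kurinczuk and Moss [DHKM2, Conj. 1.1] predicts that $A_G\cong\mathrm{End}(\mathcal W_0)$. We prove this.

**Theorem A.** *There is a unique isomorphism of Λ-algebras*
$$A_G\xrightarrow{\ \sim\ }\mathrm{End}_{\Lambda[G(F)]}(\mathcal W_0)$$
*under which f acts on $\mathrm{Hom}(\mathcal W_0,V)$ by $f(\mathrm{rec}(V))$, for every complex irreducible V that is generic of depth zero. For every Λ-algebra R it induces $A_G\otimes R\cong\mathrm{End}(\mathcal W_0\otimes R)$.*

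The semisimple parameter rec(V) is defined in §5.2 and §7.2. It is the only assignment that gives the Deligne–Lusztig parameter on inertia and is compatible with central characters, parabolic induction and regular embeddings.

**Corollary.** *Let R be an algebraically closed field over Λ, of any characteristic ℓ≠p. The irreducible R-representations that are generic of depth zero are in bijection with the closed $\hat G(R)$-orbits in $Z_G(R)$.*

Indeed, both sets are the R-points of $\mathrm{Spec}\,A_G$: the first by Theorem A and projectivity of $\mathcal W_0$, the second by geometric invariant theory.

### Previous results

* For $\mathrm{GL}_n$ the conjecture holds in all depths and at every ℓ≠p, by Helm [H] and Helm–Moss [HM].
* For symplectic, unitary and odd special orthogonal groups, [DHKM2] proves it in all depths after inverting an integer divisible by all non-banal primes.
* Zhu [Z] proves the tame categorical correspondence over $\overline{\mathbb Q}_\ell$, and its unipotent part over $\overline{\mathbb F}_\ell$ under restrictions on ℓ. Helm–Solleveld–Xu [HSX] treat the generic blocks of many groups over $\mathbb C$.
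* Fargues–Scholze [FS] construct a homomorphism to the Bernstein centre over $\mathbb Z_\ell[\sqrt q]$ when $\ell\nmid|\pi_1(\hat G)_{\rm tors}|$. They do not prove an isomorphism.
* The analogue for finite groups was proved by Li [Li] after inverting the order of the Weyl group, and by Li–Shotton [LS] after inverting the bad primes (see also [E]). Li and Shotton expected that restriction to be unnecessary.

What is new in Theorem A is the integral statement for all unramified groups at all non-banal primes, including bad primes and ℓ=2. Theorem B in §2 removes the restriction in [LS]. We do not treat positive depth or ramified groups. Nor do we prove the other assertions of [DHKM2, Conj. 1.1], namely the lift to the full Bernstein centre and the descent to $\mathbb Z[q^{-1/2}]$.

### Method

The key idea is taken from [H, §6]. The finite Gelfand–Graev algebra and its Galois counterpart are orders in one algebra, which carries a symmetrizing form computed by Curtis homomorphisms. A self-dual order cannot be enlarged while the form stays integral, so one inclusion forces equality.

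We use this form twice: in §2 to prove the finite theorem, and in §3 to determine a root of unity in a formula for local coefficients. That formula fixes a sign in the Satake transform (§§4–5). We then realise each Hecke operator as a trace on the coherent cohomology of Springer fibres (§6), in the spirit of [BCHN, Z]. An induction on leading terms, which lie in the finite algebras of Levi subgroups, finishes the proof.

### Notation

All groups carry a Frobenius-stable pinning, with torus T, unipotent group U, roots Φ, base Δ, Weyl group W and $X=X_*(T)=X^*(\hat T)$. Monomials in Λ[X] are written $\mathsf x^\mu$. We fix a Euclidean norm on X invariant under W and ϑ.

Standard Levi and parabolic subgroups are assumed rational. "Connected centre" means that $X^*(T)/\mathbb Z\Phi$ is torsion-free; this passes to Levi subgroups.

For v∈W put $\mathrm{Inv}(v)=\{\alpha>0:v\alpha<0\}$, and let $n_v$ be the Tits lift. These lifts multiply when lengths add. If α and vα are simple, $n_v$ carries the pinning vector of α to that of vα [Sp, §9.3].

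## 2. Finite groups

In §§2–4, G is defined over k, and $|G|$ means $|G(k)|$. Fix a nontrivial character $\psi_0$ of k. Let ψ(u) be $\psi_0$ of the sum of the simple root coordinates of u∈U(k), and put
$$e=e_G=|U|^{-1}\sum_u\psi(u)^{-1}u .$$
For a unipotent subgroup N, let [N] be the averaging idempotent of N(k).

Fix an isomorphism $\bar k^\times\cong\mathbb Z_{(p)}/\mathbb Z$. Let $T_w$ be the torus of type w∈W, and put φ=wϑ. The map $\mu\mapsto(q\phi-1)^{-1}\mu$ identifies $X/(q\phi-1)X$ with $T_w(k)\subset X\otimes\mathbb Z_{(p)}/\mathbb Z$. So the characters $\theta_s$ of $T_w(k)$ are indexed by
$$S_w=\{s\in\hat T(\mathbb C):\phi(s)=s^q\}.$$
Put $\mathcal S_G=(\bigcup_wS_w)/W$ and $\Phi_s=\{\alpha\in\Phi:\alpha^\vee(s)=1\}$.

Assume in this section that G has connected centre. We use three known facts.

**(F1)** [DL, §§5, 10] The stabilizer of s in W is the Weyl group $W_s$ of $\Phi_s$. We have $\mathbb C[G(k)]e=\bigoplus_{s\in\mathcal S_G}\rho_s$, with the $\rho_s$ irreducible and distinct. The only generic constituent of $R_{T_w}(\theta_s)$ is $\rho_s$, and its multiplicity is sgn(w).

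Thus $E^0_G=e\Lambda[G(k)]e$ is a ring of functions on $\mathcal S_G$. So is the image $B_G$ of $\Lambda[X]^W$.

**(F2)** [BK; Li, Prop. 2.2, Thm. 3.13] Let τ(h) be |U| times the coefficient of 1 in h. Then
$$\tau(h)=\sum_{s\in\mathcal S_G}\frac{|C_s|_p}{|C_s|_{p'}}\,h(s)=\frac1{|W|}\sum_{w\in W}\frac1{|S_w|}\sum_{s\in S_w}h(s),\tag{1}$$
where $C_s$ is the centralizer of s in the finite dual group. The lattice $B_G$ is self-dual for the form τ(hh′).

**(F3)** [Lu; Sho, Thm. 5.5] For all p and q, the functions $R_{T_w}(\theta\circ\mathrm{Norm})$ on $G(\mathbb F_{q^n})$, n≥1, are the trace functions of a single Weil complex on G. The Green functions have the form
$$Q_w(u)=\sum_i(-1)^i\,\mathrm{tr}(w\Theta_i\mid H_i).$$
Here the $H_i$ are the Springer representations attached to u. The Frobenius operators $\Theta_i$ satisfy $\Theta_iw=\vartheta(w)\Theta_i$, and their eigenvalues are algebraic integers. This fact does not require connected centre.

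**Theorem B.** *For $f\in\Lambda[X]^W$, the central element $z_f$ acting by f(s) on the Lusztig series of s lies in Λ[G(k)]. Moreover $E^0_G=B_G$.*

By the reduction to connected centre in [LS], the main theorem of that paper therefore holds for every G without inverting bad primes.

*Proof.* We may take $f=\sum a(\mu)\mathsf x^\mu$ with integer coefficients. The decomposition of the regular character [DL, 7.5] shows that the coefficient of $g^{-1}$ in $z_f$ is
$$\frac1{|G||U|}\sum_{(S,\theta)}\epsilon_G\epsilon_S\,f(\theta)\,R_S(\theta)(g),$$
where S runs over rational maximal tori and $\epsilon=(-1)^{k\text{-rank}}$. Write g=tu for the Jordan decomposition and put $C=Z_G(t)^\circ$. As in [LS], the character formula [DL, 4.2] turns this into
$$\pm\frac1{|U|}\cdot\frac1{|W_C|}\sum_{v\in W_C}\mathrm{sgn}(v)\,Q^C_v(u)\,f_v.\tag{2}$$
Here $f_v$ is the sum of the a(μ) over those μ that map to $t^{-1}$ in the torus of C of type v.

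Identify X with the cocharacters of a maximally split torus of C, on which Frobenius acts by qφ. Let $\Omega\subset X\otimes\mathbb Z_{(p)}$ be the set of lifts of $t^{-1}$. It is $W_C$-stable, and
$$f_v=\sum_{\xi\in\Omega}a(qv\phi\xi-\xi).$$
Since $|qv\phi\xi-\xi|\ge(q-1)|\xi|$, we may replace Ω by its intersection with a large ball, which is finite. Define an integer matrix acting on $\mathbb Z[\Omega]$ by
$$\Theta(\delta_\xi)=\sum_{\eta\in\Omega}a(q\phi\xi-\eta)\,\delta_\eta .$$
Because a is W-invariant, $\Theta v=\phi(v)\Theta$ and $f_v=\mathrm{tr}(v\Theta)$.

By (F3), the average over $W_C$ in (2) is the alternating sum of the traces of $\Theta_i\otimes\Theta$ on the sign-isotypic parts of $H_i\otimes\mathbb Z[\Omega]$. These traces are algebraic integers. Hence $z_f\in\Lambda[G(k)]$.

Multiplying by e gives $B_G\subset E^0_G$. Since τ is integral on the ring $E^0_G$, that ring lies in the dual lattice of $B_G$, which is $B_G$. ∎

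## 3. Local coefficients over finite fields

Now let G be arbitrary, and let P=MN be a standard parabolic such that M has connected centre. Let $\pi=\rho^M_s$, and let ρ be the unique ψ-generic constituent of $\mathrm{Ind}_P^G\pi$.

**Lemma 3.1.** *Suppose M is maximal and π is cuspidal. Put $m=|\Phi_s\cap\Phi_N|$.*

1. *If m>0, then Ind π has two constituents, and ρ has $q^m$ times the dimension of the other. If m=0, it is irreducible or has two constituents of equal dimension.*
2. *In the reducible case, the endomorphism supported on the nontrivial double coset has eigenvalues in the ratio $-1:q^m$ on ρ and on the other constituent.*
3. *In each constituent, $[N][N^-][N]$ acts on the copy of π by a positive scalar. This scalar is $q^{-m}|N|^{-1}$ for ρ, and for every constituent if m=0.*

*Proof.* The endomorphism algebra has dimension at most two. Part 1 follows from Jordan decomposition for a regular embedding of G, together with Clifford theory. Part 2 holds because that endomorphism has trace zero.

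The average of the scalars in part 3, weighted by dimension, is $|N|^{-1}$, since $N^-\cap P=1$. In the reducible case they are proportional to the squared absolute values of the eigenvalues in part 2. This determines them. ∎

Put $w_P=w_0w_0^M$ and $n_P=n_{w_P}$. Recall that $eg[N]=0$ unless $g\in Un_PP$. The s-eigenspace of $E^0_M$ in $[N]e_M\rho$ is a line, and $en_P$ maps it isomorphically onto eρ. Let y span this line.

Let $v\in W^\vartheta$ satisfy $v\Delta_M\subset\Delta$, and let P′=M′N′ be standard with M′=vM. Define the local coefficient γ(v,M,s) by
$$e\,n_{P'}[N']\,n_v\,y=\gamma(v,M,s)\;e\,n_P\,y .$$

Choose $\phi=w\vartheta\in W_M\vartheta$ with $s\in S_w$. For a root α with φ-orbit O, define a character of $\mathbb F_{q^{|O|}}^\times$ and a Gauss sum by
$$\chi_\alpha(c)=\theta_s\Big(\prod_{i=0}^{|O|-1}(\phi^i\alpha)^\vee(c^{q^i})\Big),\qquad g_O=\sum_{c\ne0}\chi_\alpha(c)^{-1}\psi_0(\mathrm{Tr}\,c).$$
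The character $\chi_\alpha$ is trivial exactly when $\alpha\in\Phi_s$.

**Theorem C.** *We have*
$$\gamma(v,M,s)=\det(v\mid X^\vartheta)\;q^{-\ell(v)}\prod_{O\subset\mathrm{Inv}(v)}(-g_O).$$
*As a function of s, this is a unit of $B_M$.*

*Proof.* **The right side is a unit.** Put D=ℓ(v). By Kondo [K], the central element $\sum_g\psi_0(\mathrm{tr}\,g)g^{-1}$ of $\Lambda[\mathrm{GL}_D(k)]$ acts on the series of $\mathrm{diag}(\alpha^\vee(s))_{\alpha\in\mathrm{Inv}(v)}$ by
$$(-1)^Dq^{D(D-1)/2}\prod_O(-g_O).$$
By Theorem B for $\mathrm{GL}_D$, this is a symmetric Laurent polynomial over Λ in the $\alpha^\vee(s)$. Since Inv(v) is $W_M$-stable, it lies in $B_M$. Its values are units and $B_M$ is finite over Λ, so it is a unit.

**Reductions.** The left side has Shahidi's usual formal properties [Sha, §3].

* It is multiplicative in v when lengths add, because the operators $[N']n_v$ are.
* It can be computed in any standard Levi L containing M and $n_v$. Indeed $en_P=en_Q\,e_Ln^L_{P\cap L}$, where Q is standard with Levi L.
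* It is unchanged if M is replaced by a smaller standard Levi $M_0$ with $w\in W_{M_0}$. Indeed one may take $y=e_Mn^M_{P_0\cap M}\,y_0$, and $n_v$ transports this formula to M′.

The right side has the same properties. We induct on the semisimple rank of G, over all finite fields at once. Factoring v into elements $w_0^Lw_0^M$, we may assume that M is maximal and $v=w_P$. By induction the formula holds whenever π is not cuspidal. It also holds over any extension of k over which M ceases to be maximal.

Bruhat decomposition gives
$$\gamma=|N|^{-1}\sum_{u'}\psi(u)\,\mathrm{tr}(e_M\,m\mid\pi),\tag{3}$$
summed over those $u'\in N'(k)$ for which $n_{P'}u'n_P=u\,n_P\,m\,u''$ with u∈N′, m∈M, u″∈N. In particular $\gamma\in E^0_M=B_M$.

**The case M=T.** We may compute in $\mathrm{SL}_2$ or $\mathrm{SU}_3$ over a field $\mathbb F_Q$. Let χ be the character attached to a simple root, and write g(χ) for its Gauss sum.

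For $\mathrm{SL}_2$, (3) reads $\gamma=Q^{-1}g(\chi)$. For $\mathrm{SU}_3$ we have $n_P=\mathrm{antidiag}(1,-1,1)$, and (3) reads
$$\gamma=Q^{-3}\sum_{c\ne0,\ c+\bar c=a\bar a}\psi_0(\mathrm{Tr}\,a)\,\chi(c)^{-1}.$$
Detect the relation $c+\bar c=a\bar a$ by additive characters of $\mathbb F_Q$, and complete the square in a. The Gauss sum of the norm form is −Q, so
$$\gamma=-Q^{-3}g(\chi)\,g(\chi|_{\mathbb F_Q^\times}).$$
Both results agree with the theorem.

Now let M≠T, and let $r\in B_M$ be the ratio of the left side to the right side.

**Step 1: |r(s)|=1.** We may assume π is cuspidal. Let $f\in\mathrm{Ind}\,\pi$ be supported on P, with f(1) a Whittaker vector, and take y to be its projection to ρ. Then
$$\|y\|^2=\frac{\dim\rho}{\dim\mathrm{Ind}\,\pi}\|f\|^2,\qquad\|en_Py\|^2=|N|^{-1}\|f\|^2.$$
So $en_P$ and $en_{P'}$ scale norms on their respective lines by the same factor. By Lemma 3.1,
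$$|\gamma|^2=\|[N^-]y\|^2/\|y\|^2=q^{-m}|N|^{-1}.$$
The right side of the theorem has the same absolute value.

**Step 2: r(s) is a root of unity.** Let $\gamma_n$ be the local coefficient for s over $\mathbb F_{q^n}$. By (F1), the trace in (3) is then $\mathrm{sgn}(w)^n$ times the value of $R^M_{T_w}(\theta_s\circ\mathrm{Norm})$ on $e_Mm$. By (F3) and the Grothendieck trace formula, $\gamma_n$ is an integer combination of n-th powers of nonzero complex numbers.

By Hasse–Davenport, the right side over $\mathbb F_{q^n}$ is $\pm a^n$ for a fixed a. Write
$$\gamma_n/a^n=\sum_im_ia_i^n,$$
with the $a_i$ distinct and the $m_i$ nonzero integers. By Step 1 and induction, this has absolute value 1 for all n≥1. Hence $\sum_{i,j}m_im_j\,\delta_{a_i\bar a_j}=\delta_1$ in the group ring $\mathbb Z[\mathbb C^\times]$.

If b is the largest or the smallest of the $|a_i|$, the coefficient of $\delta_{b^2}$ is $\sum_{|a_i|=b}m_i^2>0$. So all $|a_i|$ equal 1, and then $\sum m_i^2=1$. Thus $\gamma_n/a^n=\pm a_1^n$.

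When $T_w$ splits over $\mathbb F_{q^n}$, the representation is not cuspidal, so $a_1^n=\pm1$. This proves Step 2.

**Step 3: r=1.** For $w\in W_M$, let $r_w$ be the mean of r over $S_w$. It lies in Λ because $r\in B_M$, and its denominator is prime to p. So it is an algebraic integer.

An average of roots of unity that is an algebraic integer vanishes unless all the terms are equal (Burnside). Since r(1)=1, we get $r_w\in\{0,1\}$. Also $r_1=1$, because $S_1$ gives only non-cuspidal representations.

Now $\tau(r)\in\Lambda$, and the first formula in (1) shows that τ(r) is integral at p. So it is an algebraic integer. By the second formula it is a rational number in (0,1]. Hence τ(r)=1, every $r_w$ equals 1, and r=1. ∎

## 4. Two signs

Let G have connected centre. A *cuspidal datum* is a pair (M,s), with M standard and $s\in\hat T(\mathbb C)$, such that $\pi=\rho^M_s$ is cuspidal. Equivalently, $\Phi_s\cap\Phi_M=\emptyset$, and the unique $\phi\in W_M\vartheta$ with $\phi(s)=s^q$ satisfies
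$$X^\phi=Y:=\{\mu\in X^\vartheta:\langle\Phi_M,\mu\rangle=0\}.$$
Every class in $\mathcal S_G$ comes from a cuspidal datum.

The automorphism φ preserves $\Phi_s^+$. Let H be the unramified group with cocharacter lattice X, roots $\Phi_s$ and Frobenius φ. Its dual group is $\hat H=Z_{\hat G}(s)$, and its relative Weyl group is $W_0=W_s^\phi$.

The elements $\mathrm{Fr}\in\hat M\vartheta$ with $\mathrm{Fr}\,s\,\mathrm{Fr}^{-1}=s^q$ form one $\hat T$-coset. Each μ∈Y is a character of $\hat M\rtimes\langle\vartheta\rangle$ trivial on ϑ. The $\hat T$-conjugacy classes in the coset correspond to the points $\xi\in\mathrm{Hom}(Y,\mathbb C^\times)$, by the rule $\xi(\mu)=\mu(\mathrm{Fr})$. Let $\mathrm{Fr}_\xi$ be a representative.

A *ray* a is a class of roots in $\Phi_s$ whose restrictions to Y are positively proportional. It is a positive system of type $A_1^d$ or $A_2^d$, and φ is transitive on its simple roots. We attach to it:

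* the sign $\eta_a$, equal to 1 in type $A_1^d$ and to −1 in type $A_2^d$;
* the set $\Sigma_a$ of its d highest roots, and $\beta_a=\sum_{\alpha\in\Sigma_a}\alpha^\vee\in Y$;
* the Levi $M_a$ centralizing the kernel of a in Y, in which M is maximal;
* the set $R_a$ of roots α of $M_a$ with $\langle\alpha,\beta_a\rangle$ positive and odd;
* the sign $\varepsilon_a=\eta_a\,\mathrm{sgn}(\phi\mid R_a)$, where sgn is the sign of a permutation.

With $Q=q^d$ and $t=\varepsilon_a\mathsf x^{-\beta_a}$, put
$$c_a=\frac{1-Qt}{1-t}\quad(\text{type }A_1^d),\qquad c_a=\frac{(1-Q^2t)(1+Qt)}{1-t^2}\quad(\text{type }A_2^d).$$
For μ∈Y put
$$P_\mu=\sum_{\nu\in W_0\mu}\mathsf x^\nu\prod_{a:\ \langle a,\nu\rangle>0}c_a.\tag{4}$$

This section shows that $\varepsilon_a$ arises on both sides of the correspondence. Conjugating by $W^\vartheta$, we may assume that $M_a$ is standard and a is positive. We replace G by $M_a$ and drop the subscript.

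Let u be the product of the reflections in Σ. It commutes with φ, fixes s and negates β. Hence $u\in w_PW_M$, and j=−u is an involution of R commuting with φ.

**Lemma 4.1.** *Either Σ is contained in a base of Φ, or $\beta\in2\mathbb Z\Phi^\vee$. In the second case R is empty. In both cases j has no fixed point on R.*

*Proof.* Consider the Levi subsystem $\Phi^\vee\cap\mathbb Q\Sigma^\vee$, whose components φ permutes transitively. In each component, the roots trivial on s form a full-rank subsystem of type $A_1^r$, all of one length.

By Borel–de Siebenthal, this subsystem arises by deleting one node from the extended Dynkin diagram. So the components have type $A_1$, $C_2$ or $D_4$. Type $A_1$ gives the first case. In $A_1^2\subset C_2$ and $A_1^4\subset D_4$, the sum of the orthogonal roots is twice a root, which gives the second case.

In the first case, a root fixed by j lies in $\mathbb Q\Sigma$, hence in ±Σ. It therefore pairs evenly with β. ∎

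For a weight χ of a pinned group, consider the Weyl module with extremal weight χ. Let $\mathbf v_\chi$ be the image of a fixed highest vector under the Tits lift of the shortest Weyl element taking the highest weight to χ. If $\langle\chi,\alpha^\vee\rangle=0$, the $\mathrm{SL}_2$ of α fixes $\mathbf v_\chi$. Moreover
$$n_v\mathbf v_\chi=(-1)^{b}\,\mathbf v_{v\chi},\qquad b=\sum_{\alpha\in\mathrm{Inv}(v)}\max(0,-\langle\chi,\alpha^\vee\rangle).\tag{5}$$
For a simple reflection this follows from $n_\alpha^2=\alpha^\vee(-1)$. The general case follows by induction on length.

**Proposition 4.2.** *On $\bigoplus_{\alpha\in a}\hat{\mathfrak g}_{\alpha^\vee}$ we have*
$$\det(1-q\,\mathrm{Fr}_\xi^{-1})/\det(1-\mathrm{Fr}_\xi^{-1})=c_a(\xi).$$

*Proof.* Let ζ be the scalar by which $\mathrm{Fr}^d$ acts on the root lines of Σ. In type $A_2^d$, $\mathrm{Fr}^d$ swaps the two simple root lines of each factor. Taking their bracket shows that $\mathrm{Fr}^{2d}$ acts on them by −ζ. So in both types it suffices to prove
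$$\zeta=\mathrm{sgn}(\phi\mid R)\,\beta(\mathrm{Fr}).$$
Both sides scale by β(t) when Fr is multiplied by $t\in\hat T$, so we may choose Fr freely in its coset. Note that β(Fr) is the eigenvalue of Fr on $\mathbf v_\beta$, where ϑ acts on the Weyl module fixing the highest vector.

In the first case of Lemma 4.1, conjugate by the normalizer of $\hat T$ so that Σ⊂Δ. Write φ=vϑ and take $\mathrm{Fr}=n_v\vartheta$. It permutes the pinning vectors of Σ, so ζ=1. By (5) for $\hat G$, we have $\beta(\mathrm{Fr})=(-1)^b$, where
$$b=\#\{\alpha\in R:\alpha<0,\ \phi\alpha>0\}.$$
Now Inv(u)=Σ, so each pair {α,jα} in R contains exactly one negative root. Since φ permutes these pairs, $\mathrm{sgn}(\phi\mid R)=(-1)^b$.

In the second case write β=2λ, and choose Fr with ζ=1. Then Fr permutes d commuting $\mathfrak{sl}_2$-triples attached to Σ, so it commutes with a lift of u. This lift maps $\mathbf v_\lambda$ to a multiple of $\mathbf v_{-\lambda}$. Hence $\lambda(\mathrm{Fr})=\lambda(\mathrm{Fr})^{-1}$, and β(Fr)=1. ∎

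Let C⊂G be the connected reductive subgroup containing T whose roots are those pairing evenly with β. Its roots include Σ, and it contains M and $n=n_P$. Let ρ and ρ′ be the larger constituents of the representations of G(k) and C(k) induced from π.

Let $\mathsf A$ be the operator [N]n on π⊂ρ, and let $\mathsf A'$ be the operator [N∩C]n on π⊂ρ′. We regard both as operators on the space of π.

**Proposition 4.3.** $\mathsf A'\in\varepsilon\,\mathbb R_{>0}\,\mathsf A$.

*Proof.* If R is empty, then C=G and ε=1. So we may assume that Σ lies in a base.

Extend the pinning of M to a Frobenius-stable pinning of C. The Tits lift $n^C$ of $w_P$ in C satisfies $n=n^Cz$ with z central in M(k). The two operators are proportional by Schur's lemma. On the Whittaker vector of π they act by $\gamma_G$ and $\theta_s(z)\gamma_C$, where $\gamma_G,\gamma_C$ are the local coefficients of $w_P$. By Theorem C,
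$$\gamma_G/\gamma_C\in\mathbb R_{>0}\prod_{O\subset R}(-g_O).$$

Choose $b_\alpha\in\bar k^\times$, for α∈R, with $b_{\phi\alpha}=b_\alpha^q$ and $b_{j\alpha}=-b_\alpha$. Put $t=\prod_{\alpha\in R}\alpha^\vee(b_\alpha)\in T_w(k)$. There are three kinds of orbits O, with representative α.

* If jO≠O, then $\chi_{j\alpha}=\chi_\alpha^{-1}$. So $g_Og_{jO}$ is a positive multiple of $\chi_\alpha(-1)=\chi_\alpha(b_\alpha)^{-1}\chi_{j\alpha}(b_{j\alpha})^{-1}$.
* If jO=O and $\chi_\alpha\ne1$, then $\chi_\alpha$ is trivial on the subfield of index two, and $b_\alpha$ has trace zero to that subfield. Summing over its multiplicative cosets gives $g_O=q^{|O|/2}\chi_\alpha(b_\alpha)^{-1}$.
* If $\chi_\alpha=1$, the type is $A_2^d$ and O is its set of simple roots. Then jO=O and $g_O=-1$.

The j-stable orbits have even size, and the other orbits come in pairs. So sgn(φ|R) is −1 raised to the number of j-stable orbits. Therefore
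$$\gamma_G/\gamma_C\in\varepsilon\,\theta_s(t)^{-1}\,\mathbb R_{>0}.$$

It remains to show that $\theta_s(zt)=1$. Both z and t are defined in the simply connected cover of $G_{\rm der}$, and we work there. Since Σ lies in a base, $\prod_{\alpha\in\Sigma}\alpha^\vee$ embeds $\mathbb G_m^d$ as a subtorus. The character $\theta_s$ is trivial on its rational points. So it suffices to show that χ(zt)=1 for each weight χ orthogonal to $\Sigma^\vee$.

We have $z=(n^C_u)^{-1}n_u$. A lift of u formed in the $\mathrm{SL}_2$'s of Σ fixes $\mathbf v_\chi$, both for G and for C. Apply (5) to both groups. Since $\mathrm{Inv}(u)\setminus\Phi_C=R$ and $\langle\chi,(j\alpha)^\vee\rangle=-\langle\chi,\alpha^\vee\rangle$, we get
$$\chi(z)=\prod_{\{\alpha,j\alpha\}\subset R}(-1)^{\langle\chi,\alpha^\vee\rangle}.$$
The definition of t gives the same sign for χ(t). ∎

## 5. The Hecke algebra

Now G is a pinned reductive group over $\mathcal O$. Let $K=G(\mathcal O)$, let $K^+$ be the kernel of reduction, and let $I^+$ be the preimage of U(k).

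Extend $\psi_0$ from $\mathcal O$ to F, and define ψ on U(F) by the same formula as in §2. Every Whittaker datum arises in this way from some model and pinning, because $G_{\rm ad}(F)$ acts transitively on Whittaker data.

We regard Λ[G(k)] as the algebra of $K^+$-bi-invariant measures on K. Let $E_G=e\,\mathcal H_\Lambda(G(F))\,e$, where $\mathcal H_\Lambda$ is the Hecke algebra.

### 5.1 The module $\mathcal W_0$

The following description is known in various forms (compare [Z]). We include a proof over Λ.

**Lemma 5.1.** $\mathcal W_0\cong\text{c-Ind}_{I^+}^{G(F)}\psi$.

*Proof.* The right side has depth zero. Integration against $\psi^{-1}$ over U(F) maps it to $\mathcal W_0$. By the depth decomposition [D, App. A], it suffices to prove bijectivity on the invariants of each pro-unipotent radical $G_y^+$ of a parahoric $G_y$.

For $J=I^+$ or J=U(F), the invariants of $\text{c-Ind}_J^{G(F)}\psi$ have a basis indexed by the double cosets $JgG_y^+$ with ψ trivial on $J\cap G^+_{gy}$. The standard apartment is a fundamental domain for both groups J, so we may take y′=gy in it.

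In both cases the condition on ψ says that α(y′)≤0 for all simple α. For such y′ we have
$$I^+=U(\mathcal O)(I^+\cap G_{y'}^+),\qquad U(F)\cap G_{y'}\subset U(\mathcal O).$$
So the two index sets agree, and the map takes each basis vector to a unit multiple of the corresponding one. ∎

Thus $\mathcal W_0$ is projective, and $\mathrm{End}(\mathcal W_0\otimes R)=E_G^{\rm op}\otimes R$ for every Λ-algebra R.

### 5.2 Satake transforms

From here until §7.2, assume that G has connected centre.

Let (M,s) be a cuspidal datum and $\xi\in\mathrm{Hom}(Y,\mathbb C^\times)$. Inflate π to $M(\mathcal O)$, let μ(ϖ) act by ξ(μ) for μ∈Y, and compactly induce to M(F). This gives an irreducible supercuspidal representation. Let I(ξ) be its normalized parabolic induction to G(F).

Every irreducible V with eV≠0 is a subquotient of some I(ξ) [M2]. We put
$$\mathrm{rec}(V)=(\mathrm{Fr}_\xi,s).$$
This is compatible with central characters when Frobenius is the arithmetic lift fixing a compatible system of prime-to-p roots of −ϖ.

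Since $I(\xi)^{K^+}=\mathrm{Ind}_{P(k)}^{G(k)}\pi$, the space eI(ξ) is a line. An element $h\in E_G$ acts on it through a Laurent polynomial $\hat h(M,s)\in\mathbb C[Y]$. Associate induced representations have the same constituents, so
$$\hat h(vM,vs)=v\,\hat h(M,s)\qquad(v\in W^\vartheta,\ vM\text{ standard}).\tag{6}$$

For dominant $\lambda\in X^\vartheta$, let $E_\lambda\subset E_G$ consist of the elements supported on Kλ(ϖ)K. Then $E_G=\bigoplus_\lambda E_\lambda$.

**Proposition 5.2.** *The map $h\mapsto(\hat h(M,s))_{(M,s)}$ is injective. If $h\in E_\lambda$, then $\hat h(M,s)$ is a linear combination of the $P_\mu$ with μ∈Wλ∩Y. Each $P_\mu$ equals $\sum_{\nu\in W_0\mu}\mathsf x^\nu$ plus monomials of smaller norm.*

In particular, $E_G$ is commutative.

*Proof.* **The algebra of the type.** For $y\in Y_{\mathbb R}$, the reductive quotient of $G_y$ has roots $\{\alpha:\alpha(y)\in\mathbb Z\}$. It equals $M_k$ outside a locally finite union of hyperplanes, which we call walls. Choose $y_0$ near 0, off the walls, so that $\mathcal P=G_{y_0}$ is the preimage of P(k). Let $\mathcal H$ be the complex Hecke algebra of $(\mathcal P,\pi)$.

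We use Morris's description of $\mathcal H$ [M1, Thm. 7.12]. It has a basis indexed by the stabilizer of π in the extended affine Weyl group, each element supported on the corresponding double coset. By (F1), this stabilizer is $Y\rtimes W_0$.

A wall is *relevant* if, at a general point of it, the representation induced from π has two constituents of unequal dimension. The ratio of the dimensions is its parameter. Then $\mathcal H$ is the Iwahori–Hecke algebra of the relevant walls, extended by a twisted group algebra of the stabilizer of their alcove containing $y_0$.

By Lemma 3.1, the parameter at y is $q^m$ with $m=\#\{\alpha\in\Phi_s^+:\alpha(y)\in\mathbb Z\}$. These are exactly the walls and parameters of the Iwahori–Hecke algebra $\mathcal H_H$ of H(F).

The pair $(\mathcal P,\pi)$ is a cover of $(M(\mathcal O),\pi)$ [M2, BuK]. So, for dominant μ∈Y, the operators given by the double cosets $\mathcal P\mu(\varpi)\mathcal P$ commute. Up to positive factors they give the action of μ(ϖ) on Jacquet modules.

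These μ generate Y. Hence Morris's cocycle is symmetric, and therefore trivial. We obtain a support-preserving isomorphism $\mathcal H\cong\mathcal H_H$. Under it, I(ξ) corresponds to the unramified principal series with parameter ξκ, for a fixed character κ of Y.

**Macdonald's formula.** We have $\mathcal W_0\otimes\mathbb C=\bigoplus_s\text{c-Ind}_K^{G(F)}\rho_s$. There are no maps between different summands, by the Mackey formula and the fact that Harish-Chandra restriction preserves the class of s. The factor of $E_G\otimes\mathbb C$ belonging to s is $e_-\mathcal He_-$, where $e_-$ is the sign idempotent of the finite Hecke algebra.

This factor has the basis $e_-T_\mu e_-$, with μ∈Y dominant for H, and $e_-T_\mu e_-$ is supported in Kμ(ϖ)K. Apply Macdonald's formula [Mac] for H, with the parameters inverted because we use the sign idempotent. It shows that the transform of $e_-T_\mu e_-$ is a nonzero multiple of (4), with $\kappa(\beta_a)^{-1}$ in place of $\varepsilon_a$, as soon as κ is $W_0$-invariant.

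The transforms are precisely the functions ξ↦f(ξκ) with $f\in\mathbb C[Y]^{W_0}$. They are $W_0$-invariant by (6). So κ is $W_0$-invariant, and in particular $\kappa(\beta_a)=\pm1$. The usual triangularity of Macdonald's polynomials now gives the proposition, provided that $\kappa(\beta_a)=\varepsilon_a$.

**The sign.** Let V correspond to the Steinberg character of $\mathcal H_H$. It is a subquotient of some I(ξ) with ξκ positive real. For y off the walls, let $V_y$ be the π-isotypic part of $V^{G_y^+}$. Let $p_{y'y}:V_y\to V_{y'}$ be averaging over $G_{y'}^+$.

By Iwahori factorization, these maps compose transitively along paths that cross no wall twice. Crossing one wall and returning is a positive operator, by Lemma 3.1(3). Hence all $V_y$ are isomorphic to π, and the maps $p_{y'y}$ identify them consistently up to positive scalars.

Let g∈G(F) normalize M and $M(\mathcal O)$ and represent an element of $Y\rtimes W_0$. Put $\mathsf A(g)=p_{y,gy}\circ g$. Up to positive scalars, this is independent of y and multiplicative in g. The description of Jacquet modules gives
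$$\mathsf A(\mu(\varpi))\in\kappa(\mu)^{-1}\mathbb R_{>0}$$
for dominant μ, and hence for all μ∈Y.

At a general point of a relevant wall, an adjacent $V_y$ generates the larger constituent for the reductive quotient. For the walls of the base alcove of H, this follows from Lemma 3.1(2), because the simple generators of $\mathcal H_H$ act by −1. Here we may move $y_0$ within that alcove, since crossing an irrelevant wall and returning is a constant independent of V. The other relevant walls are translates of these under $Y\rtimes W_0$.

Take a general point $y_1$ of the wall a=0, and put $y_2=y_1-\beta_a/2$. The reductive quotients at $y_1$ and $y_2$ are the groups $M_a$ and C of §4. The second identification is conjugation by $(\beta_a/2)(\varpi)\in C_{\rm ad}(F)$. This conjugation is trivial on M and sends n to $\beta_a(\varpi)n$.

Thus $\mathsf A(n)=\mathsf A$ and $\mathsf A(\beta_a(\varpi)n)=\mathsf A'$, up to positive scalars. Proposition 4.3 gives $\kappa(\beta_a)=\varepsilon_a$. ∎

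### 5.3 Leading terms

Let $\lambda\in X^\vartheta$ be dominant, and let Q=LN be the standard parabolic whose Levi $L=L_\lambda$ centralizes λ.

**Proposition 5.3.** *There is a Λ-linear bijection $B_L\to E_\lambda$, $b\mapsto h_{\lambda,b}$, with the following property. For every cuspidal datum with M⊂L, the coefficient of $\mathsf x^\lambda$ in $\hat h_{\lambda,b}(M,s)$ is b(s).*

*Proof.* Put z=λ(ϖ), and let D be the normalized measure on $K^+zK^+$. It commutes with L(k), and $D=[N^-]D[N]$.

For g∈G(k), we have $eg[N^-]=0$ unless $g\in UQ^-$, and $[N]ge=0$ unless $g\in Qn_Q^{-1}U$. Hence $E_\lambda$ consists of the elements
$$e\,b\,D\,n_Q^{-1}e,\qquad b\in E^0_L=B_L .$$

Write $I(\xi)=\mathrm{Ind}_Q^GV'$. Its $K^+$-invariants are functions on G(k). Decompose the action of D into parts homogeneous under unramified twists of V′. We compute the part of the same degree as $\mathsf x^\lambda$.

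For g∈K write gz∈N(F)lK with l∈L(F). Let $\mathbf v$ generate the line $\bigwedge^{\dim N}\mathrm{Lie}\,N$ in $\bigwedge^{\dim N}\mathrm{Lie}\,G$. Then $\delta_Q(l)^{-1}=\|z^{-1}g^{-1}\mathbf v\|$. This equals $\delta_Q(z)^{-1}$ exactly when the $\mathbf v$-coordinate of $g^{-1}\mathbf v$ is a unit, that is, when g reduces into $QN^-$.

For such an element $g=u\,l_1u^-$, we have $gz\in u\,l_1zK^+$. So the required part of D is
$$c\,\xi(\lambda)\,[N^-]\circ\mathrm{pr},$$
where c is a power of $\sqrt q$ and pr restricts a function to Q(k).

Let f be supported on Q(k), with f(1) spanning $e_LV'$. Then $en_Qf$ spans eI(ξ), and $\mathrm{pr}(n_Q^{-1}en_Qf)=|N|^{-1}f$.

Let Q′=L′N′ be the standard parabolic conjugate to $Q^-$. The element $\zeta=n_{Q'}n_Q$ is central in L(k), and $n_{Q'}[N']n_Q=[N^-]\zeta$. Therefore
$$e[N^-]f=\theta_s(\zeta)^{-1}\gamma(w_Q,L,s)\,en_Qf .$$

It follows that the coefficient of $\mathsf x^\lambda$ in the transform of $e\,b\,D\,n_Q^{-1}e$ is
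$$b(s)\cdot c\,|N|^{-1}\theta_s(\zeta)^{-1}\gamma(w_Q,L,s).$$
By Theorems B and C, the factor multiplying b(s) is a unit of $B_L$. Rescaling b by this unit proves the proposition. ∎

## 6. Functions on the space of parameters

The scheme $Z_G$ is flat, and its fibre over $\mathbb C$ is reduced [DHKM1, §2]. So a function on it is determined by its complex values.

For $f\in A_G$, define $\hat f(M,s)\in\mathbb C[Y]$ by $\xi\mapsto f(\mathrm{Fr}_\xi,s)$. Conjugating by $n_v$ shows that these transforms also satisfy (6).

**Lemma 6.1.** *The transform $\hat f(M,s)$ determines f at all complex points where the semisimple part of σ is conjugate to s.*

*Proof.* It suffices to consider closed orbits. There Fr and σ generate a group with reductive Zariski closure [R]. The closure of ⟨σ⟩ is normal in it, so σ is semisimple, and we may take σ=s.

Then Fr ranges over a coset of the connected group $\hat H$. The elements $\mathrm{Fr}_\xi$ normalize a Borel pair of $\hat H$, so their $\hat H$-conjugates are dense in that coset. ∎

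The next lemma extends the argument with regular elements in [H, §5], which Helm credits to Shotton.

**Lemma 6.2.** *Suppose $f\in A_G$ depends only on the class of σ in $\mathcal S_G$. Then the resulting function b on $\mathcal S_G$ lies in $B_G$.*

*Proof.* Put $\mathfrak c=\hat T/\!/W$. The derived group of $\hat G$ is simply connected. So, by Steinberg [St], $\hat G^{\rm reg}\to\mathfrak c$ is smooth and surjective, and its geometric fibres are single conjugacy classes. The conjugation map
$$\hat G\times\hat G^{\rm reg}\to\hat G^{\rm reg}\times_{\mathfrak c}\hat G^{\rm reg}$$
is a surjection of smooth schemes whose fibres have the expected dimension. It is therefore faithfully flat.

Let $\mathrm{Spec}\,B'\subset\mathfrak c$ be the subscheme where ϑ agrees with the map induced by q-th powers. A regular σ above a geometric point of Spec B′ has semisimple part of order prime to p. Since p is invertible, $\sigma^q$ is also regular.

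By base change, the open part of $Z_G$ where σ is regular is faithfully flat over B′. In particular B′ embeds in $\mathcal O(Z_G)$, so $B'=B_G$.

The values of b are algebraic, so $Nb\in B_G$ for some integer N>0. This element is divisible by N in $\mathcal O(Z_G)$. By faithful flatness it is divisible by N in $B_G$. ∎

**Proposition 6.3.** *Let $\lambda\in X^\vartheta$ be dominant, $L=L_\lambda$ and $b\in B_L$. There is $f_{\lambda,b}\in A_G$ such that each $\hat f_{\lambda,b}(M,s)$ is a linear combination of the $P_\mu$ with μ∈Wλ∩Y. If M⊂L, the coefficient of $\mathsf x^\lambda$ is b(s).*

*Proof.* **Construction.** Let $\hat Q^-$ be the parabolic with Levi $\hat L$ that contains the negative Borel, and put $\mathcal X=\hat G/\hat Q^-$. Let $\mathcal L$ be the $\hat G\rtimes\langle\vartheta\rangle$-equivariant line bundle whose fibre at the base point is λ. Put
$$\mathcal Y=\{(\sigma,x)\in\hat G\times\mathcal X:\sigma x=x\}.$$
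A lift of b to $\Lambda[X]^{W_L}=\mathcal O(\hat L)^{\hat L}$ defines an invariant function on $\mathcal Y$.

The derived direct image $\mathcal K$ of $\mathcal L$ under the projective map $\mathcal Y\to\hat G$ is an equivariant perfect complex. Indeed it is defined over $\mathbb Z$, where $\hat G$ is regular. The map $(\sigma,x)\mapsto(\sigma^q,x)$ induces a morphism $[q]^*\mathcal K\to\mathcal K$, where [q] is the q-th power map.

On $Z_G$ we obtain the endomorphism
$$\sigma^*\mathcal K\xrightarrow{\ \mathrm{Fr}\ }(\sigma^q)^*\mathcal K\longrightarrow\sigma^*\mathcal K\xrightarrow{\ b\ }\sigma^*\mathcal K .$$
Let $f_{\lambda,b}\in A_G$ be its trace.

**Evaluation.** Traces commute with base change. At the point $(\mathrm{Fr},s)=(\mathrm{Fr}_\xi,s)$, the endomorphism is b times pullback along
$$\Psi(\sigma,x)=(\mathrm{Fr}^{-1}\sigma^q\,\mathrm{Fr},\ \mathrm{Fr}^{-1}x).$$

The smooth varieties $\mathcal Y$ and $\{s\}\times\mathcal X$ meet in the smooth scheme $\mathcal X^s$. So the Tor sheaves of their intersection are $\bigwedge^i\mathcal E^\vee$, where $\mathcal E$ is the excess bundle. If $\mathfrak q_x$ is the Lie algebra of the stabilizer of x, then
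$$\mathcal E_x=\hat{\mathfrak g}/(\mathfrak q_x+(1-\mathrm{Ad}\,s)\hat{\mathfrak g})=\hat{\mathfrak h}/(\hat{\mathfrak h}\cap\mathfrak q_x)=T_x\mathcal X^s .$$
The derivative of [q] at s is $1+\mathrm{Ad}\,s+\dots+\mathrm{Ad}\,s^{q-1}$, which is q on $\hat{\mathfrak h}$. So Ψ acts on $\mathcal E$ by $q\,\mathrm{Fr}^{-1}$, and on the tangent bundle of $\mathcal X^s$ by $\mathrm{Fr}^{-1}$.

The $\hat T$-fixed points $x_\nu$ of $\mathcal X$ are indexed by ν∈Wλ. The variety $\mathcal X^s$ is the union of their Bruhat cells for $\hat H$, and Fr permutes these cells through φ. For general ξ, the fixed points of Fr are therefore exactly the $x_\nu$ with ν∈Y, and they are nondegenerate.

For such ν write $\nu=v_\nu\lambda$ with $v_\nu\in W^\vartheta$. Then Fr acts on $\mathcal L_{x_\nu}$ by ξ(ν). The tangent space at $x_\nu$ is the sum of the $\hat{\mathfrak g}_{\alpha^\vee}$ with $\alpha\in\Phi_s$ and ⟨α,ν⟩>0.

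The holomorphic Lefschetz formula [AB] and Proposition 4.2 now give
$$\hat f_{\lambda,b}(M,s)=\sum_{\nu\in W\lambda\cap Y}b(v_\nu^{-1}s)\;\mathsf x^\nu\prod_{\langle a,\nu\rangle>0}c_a .$$
The factor $b(v_\nu^{-1}s)$ is constant on $W_0$-orbits, because $W_0$ fixes s. Both assertions follow. ∎

## 7. Proof of Theorem A

### 7.1 Connected centre

By Proposition 5.2 and Lemma 6.1, the transforms embed both $E_G$ and $A_G$ as subrings of $\prod_{(M,s)}\mathbb C[Y]$. We show that the images coincide.

Given a datum (M,s) and μ∈Y, there is $v\in W^\vartheta$ such that λ=vμ is dominant and vM is standard. To find v, make a general point of $Y_{\mathbb R}$ near μ dominant. Then $vM\subset L_\lambda$. By (6), all coefficients of a transform are therefore determined by the coefficients of dominant monomials, taken over all data.

**$E_G\subset A_G$.** By Propositions 5.2 and 6.3, the transforms of $h_{\lambda,b}$ and $f_{\lambda,b}$ are combinations of the $P_\mu$ with μ∈Wλ∩Y. By Propositions 5.3 and 6.3, they have the same coefficient of $\mathsf x^\lambda$ at every datum in $L_\lambda$.

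By the previous paragraph, they have the same coefficient of $\mathsf x^\mu$ for all μ∈Wλ∩Y at every datum. Triangularity gives $h_{\lambda,b}=f_{\lambda,b}$. These elements span $E_G$.

**$A_G\subset E_G$.** Let $f\in A_G$ be nonzero. Among the exponents occurring in its transforms, choose a dominant λ of maximal norm. Put $L=L_\lambda$.

The connected centre of $\hat L$ acts on $Z_L$ by multiplying Fr, and this action grades $A_L$. Let $f_\lambda\in A_L$ be the component of $f|_{Z_L}$ whose weight is the restriction of λ.

If $\mathsf x^\mu$ occurs in a transform of $f_\lambda$, then $\mu-\lambda\in\mathbb Q\Phi_L^\vee$, which is orthogonal to λ. Maximality of |λ| forces μ=λ. So all transforms of $f_\lambda\cdot\lambda(\mathrm{Fr})^{-1}$ are constant. By Lemmas 6.1 and 6.2 for L, this function is an element b of $B_L$.

The transforms of $f-h_{\lambda,b}$ then contain no exponent from $W^\vartheta\lambda$. Every new exponent has smaller norm. There are finitely many lattice points of bounded norm, so repeating this step gives $f\in E_G$.

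The resulting isomorphism has the stated compatibility by construction. It is unique because the characters eV separate the elements of $E_G$. The proof also shows that $A_G\cong\bigoplus_\lambda B_{L_\lambda}$ as a Λ-module.

### 7.2 General G

Let Z(G) be the centre of G. Embed G in $G'=(G\times T)/Z(G)$, which has connected centre, and let D=G′/G, an unramified torus. Dually, $\hat G=\hat G'/\hat D$.

The diagonalizable group scheme $Z_D$ acts on $Z_{G'}$ by multiplication. The map $Z_{G'}\to Z_G$ is a $Z_D$-torsor. Indeed, a local lift of (Fr,σ) satisfies the defining relation up to an element of $\hat D$. This error can be corrected fppf-locally, because ϑ−q is an isogeny of $\hat D$. By flatness, $A_G$ is the ring of $Z_D(\mathbb C)$-invariants in $A_{G'}$.

A point of $Z_D(\mathbb C)$ defines a depth-zero character of D(F), and every such character arises in this way. These characters act on $E_{G'}$ by multiplication of measures. The invariants are the elements supported on $G(F)I'^+$. Since $I'^+\cap G(F)=I^+$, they form the algebra $E_G$.

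Twisting I(ξ) by such a character multiplies $(\mathrm{Fr}_\xi,s)$ by the corresponding point of $Z_D(\mathbb C)$. So the isomorphism $A_{G'}\cong E_{G'}$ is equivariant, and taking invariants gives
$$A_G\cong E_G .$$

Finally, $E_G$ is a direct summand of $E_{G'}$ as an $E_G$-module, so each complex character of $E_G$ extends to $E_{G'}$. Given V, let V′ be the irreducible representation of G′(F) attached to an extension of the character eV. Then V is a subquotient of $V'|_{G(F)}$.

Define rec(V) to be the image of rec(V′). Every $f\in A_G$ acts on eV by f(rec(V)). Since invariant functions separate closed orbits, rec(V) does not depend on the choice of V′. Uniqueness follows as before, and Lemma 5.1 gives the statement about base change. ∎
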